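# Landau damping uniformly in the collision frequency for the Vlasov–Poisson–Boltzmann and Vlasov–Poisson–Landau systems in the Gevrey‑3 class

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the Maxwellian is nonlinearly stable for the Vlasov–Poisson–Boltzmann system on $\mathbb T^3\times\mathbb R^3$, in a neighbourhood that does not depend on the collision frequency $\nu\in[0,1]$. We obtain Landau damping, relaxation to equilibrium and the long‑time collisionless limit. The result covers the whole range of cutoff potentials, all non‑cutoff inverse power laws, and the Landau–Coulomb operator. The data need only be Gevrey‑3, the best regularity known even without collisions. The main step is a nonlinear variation of constants formula, which gives the density an equation with the same echo bounds as in the collisionless case.

## 1. Introduction

Let $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$, with measure normalized to one. We study

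$$\partial_tF+v\cdot\nabla_xF+E\cdot\nabla_vF=\nu Q(F,F),\qquad E=-\nabla\phi,\quad -\Delta\phi=\int F\,dv-1, \tag{1.1}$$

near $\mu=(2\pi)^{-3/2}e^{-|v|^2/2}$. The Boltzmann operator is

$$Q(g,h)=\iint|v-v_*|^\gamma b(\cos\theta)\,(g_*'h'-g_*h)\,d\sigma\,dv_*,$$

where, after the usual symmetrization, $b$ is supported in $0<\theta\le\pi/2$. We treat three cases.

* **(C) Cutoff.** Here $-3<\gamma\le1$ and $0<b\le C$. We put $s=0$.
* **(NC) Non‑cutoff.** Here $b\simeq\theta^{-2-2s}$, the function $\theta^{2+2s}b$ has a limit at $0$, and $0<s<1$, $\gamma>-3$, $-\frac32<\gamma+2s\le2$. This includes all inverse power laws with $\gamma>-3$.
* **(L) Landau–Coulomb.** Here $Q(g,h)=(\Phi*g):\nabla^2h+8\pi gh$, with $\Phi(z)=|z|^{-1}(I-z\otimes z/|z|^2)$. We put $\gamma=-3$, $s=1$.

In all cases let $\kappa=\max\{0,-s-\gamma/2\}$.

### Previous results

For fixed $\nu>0$, stability of $\mu$ is due to Guo for hard spheres [G1] and for (L) [G4], and to Duan–Liu for non‑cutoff kernels [DL]. Duan–Yang–Zhao [DYZ] treated moderately soft cutoff potentials, and Xiao–Xiong–Zhao [XXZ] the whole cutoff range, on $\mathbb R^3$. These proofs rely on collisional dissipation, so the admissible perturbations shrink to zero with $\nu$.

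For $\nu=0$, stability comes from Landau damping. It was proved by Mouhot–Villani [MV], extended to Gevrey classes below $3$ in [BMM, GNR], and extended to Gevrey‑3 by Ionescu–Pausader–Wang–Widmayer [IPWW].

The regime $0<\nu\ll1$ joins these two theories. The best results there are as follows.

* For (L), Chaturvedi–Luk–Nguyen [CLN] allow Sobolev perturbations of size $O(\nu^{1/3})$, and this exponent is sharp [ZZ]. Bedrossian–Zhao–Zi [BZZ2] allow a size independent of $\nu$, but only in Gevrey classes below $2$.
* For (NC), Lei–Liu–Xiao–Zhao [LLXZ] allow Sobolev perturbations of size $O(\nu^{1/(1+2s)})$.
* For Fokker–Planck collisions, a size independent of $\nu$ is allowed in Gevrey classes below $3$ [BZZ1]. See [T, M] for linear collision models.

To my knowledge, no stability result uniform in $\nu$ was known for the nonlinear Boltzmann operator, in any regularity class.

### The theorem

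Let $\|\cdot\|$ be the norm of $L^2(\mu^{-1}dx\,dv)$. For functions of $x$ alone, it denotes the $L^2_x$ norm. Let $\mathcal S$ be the space of $H$ such that $H/\sqrt\mu$ is smooth in $x$ and Schwartz in $v$. Put

$$\|H\|_{\mathcal G(\lambda)}^2=\sum_{n\ge0}\frac{\lambda^{2n}}{(n!)^6}\|\nabla_{x,v}^nH\|^2,\qquad F^\sharp(t,x,v)=F(t,x+tv,v).$$

As usual, the data have the conserved quantities of $\mu$:

$$\iint F_{\rm in}=1,\qquad\iint vF_{\rm in}=0,\qquad\iint|v|^2F_{\rm in}+\int|E_{\rm in}|^2=3. \tag{1.2}$$

**Theorem.** *Let $Q$ be as in (C), (NC) or (L), and let $\lambda_0>0$. There are $\varepsilon_0,\lambda_1,c,C>0$, depending only on $Q$ and $\lambda_0$, with the following property. Suppose $F_{\rm in}\ge0$ satisfies (1.2) and $\varepsilon:=\|F_{\rm in}-\mu\|_{\mathcal G(\lambda_0)}\le\varepsilon_0$. Then for every $\nu\in[0,1]$, (1.1) has a unique solution $F^\nu\in C^1([0,\infty);\mathcal S)$ with these data. It is nonnegative and satisfies the following for all $t\ge0$.*

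1. *Landau damping:*
$$|\hat E^\nu_k(t)|\le C\varepsilon\,e^{-c(|k|\langle t\rangle)^{1/3}}.$$
2. *Stability and relaxation: with $\alpha=\min\{\frac13,\frac1{1+6\kappa}\}$,*
$$\|F^{\nu\sharp}(t)-\mu\|_{\mathcal G(\lambda_1)}\le C\varepsilon\,e^{-c(\nu t)^\alpha}.$$
3. *Integrated dissipation, which is enhanced when $s>0$:*
$$\nu\int_0^\infty t^{2s}\Big\|F^\nu-\int F^\nu dx\Big\|_{L^2(dx\,dv)}^2dt\le C\varepsilon^2.$$
4. *Collisionless limit:*
$$\|(F^\nu-F^0)^\sharp(t)\|_{\mathcal G(\lambda_1)}\le C\varepsilon\nu\langle t\rangle^{1+2s},\qquad\|E^\nu(t)-E^0(t)\|_{L^\infty}\le C\varepsilon\nu\,e^{-ct^{1/3}}.$$

For (C) and (NC) this removes the dependence of the size of the data on $\nu$. For (L) it extends the $\nu$‑independent theory from below Gevrey‑2 to Gevrey‑3.

The theorem is posed on the torus, like the Landau damping results above, and does not contain the whole‑space results for fixed $\nu$. Statement 3 is weaker than the pointwise‑in‑time enhanced dissipation obtained in [CLN, BZZ2, LLXZ] under their hypotheses.

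### Idea of the proof

The density equation contains nonlinear collision terms that carry no factor of $E$, and so do not share its decay. These are the "collisional echoes" of [BZZ2]. We never treat them as sources.

Instead, let $F_\tau$ be the solution obtained by switching off the field at time $\tau$, and write $F(t)=F_0(t)+\int_0^t\partial_\tau F_\tau(t)\,d\tau$. This is Alekseev's formula [A]. The integrand carries a factor $E(\tau)$. The field‑free flow loses no Gevrey radius, so the integrand keeps the regularity available at time $\tau$. The resulting kernel obeys the collisionless bounds.

We also use several known tools:

* commuting vector fields, their frequency shifts and their Gevrey sums [CLN, BZZ2];
* Guo's weight $e^\phi$ [G4];
* Kawashima's compensating function [K];
* the Schur test for echoes [BMM];
* a time‑dependent weight modelled on that of [IPWW].

Throughout, implicit constants may depend on $Q$ and on a small radius $\lambda$, fixed in Section 4. They never depend on $\nu$, on times, on frequencies, or on the small parameter $\delta$ introduced in Section 3.

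## 2. Preliminaries

### 2.1 The collision operator

Let $\langle\cdot,\cdot\rangle$ and $|\cdot|_0$ be the inner product and norm of $L^2(\mu^{-1}dv)$. Let $Lh=-Q(\mu,h)-Q(h,\mu)$. It is symmetric and nonnegative, with kernel ${\rm span}\{1,v,|v|^2\}\mu$. Let $P$ be the orthogonal projection onto the kernel, and $P^\perp=I-P$. Define

$$|h|_D^2=\langle Lh,h\rangle+|Ph|_0^2 .$$

Let $|\cdot|_{D'}$ be the dual norm, and let $\|\cdot\|_D,\|\cdot\|_{D'}$ be the corresponding $L^2_x$ norms.

We quote two facts. First, for $f=h/\sqrt\mu$,

$$|\langle v\rangle^{s+\gamma/2}f|_{L^2}+|\langle v\rangle^{\gamma/2}f|_{H^s}\lesssim|h|_D\lesssim|\langle v\rangle^{s+\gamma/2}f|_{H^s}. \tag{2.1}$$

See [G3, XXZ] for (C), [AMUXY, Props. 2.1, 2.2] for (NC), and [G2] for (L). In particular $|\langle v\rangle^{-\kappa}h|_0\lesssim\min\{|h|_0,|h|_D\}$.

Second, in cases (NC) and (L),

$$|Q(g,h)|_{D'}+|Q(h,g)|_{D'}\lesssim|g|_0|h|_D+|g|_D|\langle v\rangle^{-\kappa}h|_0. \tag{2.2}$$

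For (NC) with $\gamma+2s<0$, this follows from [AMUXY, Thm. 1.2]. In the other cases it follows from $|Q(g,h)|_{D'}\lesssim|\langle v\rangle^{-\kappa}g|_0|h|_D$; see [GS, Thm. 2.1] for (NC) and [SZ] for (L).

**Lemma 2.1.** *In case (C),*

$$|Q(g,h)|_{D'}+|Q(h,g)|_{D'}\lesssim|\langle v\rangle^3g/\sqrt\mu|_{L^\infty}\,|h|_D. \tag{2.3}$$

*In all cases, with $\varpi=\mu^{1/4}$,*

$$\Big|\int Q(g,h)e^{-i\xi\cdot v}dv\Big|\lesssim\langle\xi\rangle^2|g|_0|h|_0, \tag{2.4}$$

$$|Q(\varpi f_1,\varpi f_2)|\lesssim\langle v\rangle^2\varpi\,\|f_1\|_{C^2}\|f_2\|_{C^2}. \tag{2.5}$$

*Proof.* Let $B=|v-v_*|^\gamma b$. In case (C), Cauchy–Schwarz and the pre‑post collisional change of variables give

$$|\langle Q(\sqrt\mu f_1,\sqrt\mu f_2),\sqrt\mu f_3\rangle|\le2\Big(\iiint B|f_{1*}|^2|f_2|^2\Big)^{1/2}\Big(\iiint B\mu_*|f_3|^2\Big)^{1/2}.$$

The right side is symmetric in $f_1,f_2$, and $\int|v-v_*|^\gamma\langle v_*\rangle^{-6}dv_*\lesssim\langle v\rangle^\gamma$. This proves (2.3).

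For $\Psi\in C^2_b(\mathbb R^6)$, the azimuthal average of $\Psi(v',v_*')-\Psi(v,v_*)$ is $O(\min\{1,\langle v-v_*\rangle^2\theta^2\})\|\Psi\|_{C^2}$. Hence

$$\Big|\int b\,[\Psi(v',v'_*)-\Psi(v,v_*)]\,d\sigma\Big|\lesssim\langle v-v_*\rangle^{2s}\|\Psi\|_{C^2}.$$

Taking $\Psi=e^{-i\xi\cdot v}$ in the weak form of $Q$ gives (2.4), since $\gamma>-3$. Taking $\Psi=f_1(v_*)f_2(v)$ gives (2.5), since $\varpi'\varpi_*'=\varpi\varpi_*$ and $\gamma+2s\le2$.

In case (L), (2.5) is immediate. The bound (2.4) follows from $\int Q(g,h)\psi=\iint g_*h\,(\Phi:\nabla^2\psi+2\,{\rm div}\,\Phi\cdot\nabla\psi)$, with $\Phi$ evaluated at $v-v_*$. ∎

### 2.2 Vector fields

Let $Y=t\nabla_x+\nabla_v$ and $Z=(\nabla_x,Y)$. For a *shift* $\zeta\in\mathbb Z^3\times\mathbb R^3$, put $Z_\zeta=Z-i\zeta$. These operators commute with $\partial_t+v\cdot\nabla_x$. By translation invariance,

$$Z_\zeta Q(G,H)=Q(ZG,H)+Q(G,Z_\zeta H)=Q(Z_\zeta G,H)+Q(G,ZH).$$

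Also $|\nabla_vH|\le\langle t\rangle|ZH|$. We write $Z_\zeta^nH$ for the tensor of all $n$‑fold derivatives, and put $\|H\|_{(m)}^2=\sum_{n\le m}\|Z_\zeta^nH\|^2$. The norm $\|H\|_{(m),D}$ is defined likewise.

The functions

$$e_{k,\beta}=e^{i\zeta\cdot(x-tv,v)}e^{ik\cdot(x-tv)}\,\partial^\beta\mu/\sqrt{\beta!}$$

form an orthonormal basis. The components of $Z_\zeta$ map $e_{k,\beta}$ to $ik_je_{k,\beta}$ and to $\sqrt{\beta_j+1}\,e_{k,\beta+e_j}$. So $\|\cdot\|_{(m)}^2$ is diagonal in this basis, with weight comparable to $(1+|k|^2+|\beta|)^m$.

Since $v_j\partial^\beta\mu=-\partial^{\beta+e_j}\mu-\beta_j\partial^{\beta-e_j}\mu$, the vector fields also control velocity weights. Using Sobolev's inequality in the variables $(x-tv,v)$ as well, we get, uniformly in $t$ and $\zeta$,

$$\|vH\|\le2\|Z_\zeta H\|,\qquad\|\langle v\rangle^3H/\sqrt\mu\|_{L^\infty}\lesssim\|H\|_{(8)}. \tag{2.6}$$

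Together with (2.2), (2.3) and $H^2_x\subset L^\infty_x$, this gives in all cases

$$\|Q(G,H)\|_{D'}+\|Q(H,G)\|_{D'}\lesssim\|G\|_{(8)}\|H\|_D+\|G\|_{(8),D}\|\langle v\rangle^{-\kappa}H\|. \tag{2.7}$$

For $\zeta=0$ we also have

$$\|H\|_D\lesssim\langle t\rangle^s\|H\|_{(2)},\qquad\|H\|\lesssim\langle t\rangle^s\sum_{n\le2}\|Z^nH\|_{D'}. \tag{2.8}$$

The first bound follows from (2.1) by interpolation. For the second, use the basis to find $\Psi$ with $\sum_{n\le2}(Z^nH,Z^n\Psi)=\|H\|^2$ and $\|\Psi\|_{(4)}\lesssim\|H\|$, and apply the first bound to $Z^n\Psi$. In particular $Q:\mathcal S\times\mathcal S\to\mathcal S$ is continuous.

### 2.3 Gevrey sums

Call a sequence $w$ *admissible with rate $q\le1$* if $w_0=1$ and

$$w_{n+1}\le q(n+1)^{-3}w_n,\qquad w_n\gtrsim(q/3)^n(n!)^{-3}.$$

Put $\|H\|_{w,\zeta}^2=\sum_nw_n^2\|Z_\zeta^nH\|^2$, and define $\|H\|_{w,\zeta,D}$ and $\|H\|_{w,\zeta,D'}$ likewise. We omit $\zeta$ when it is zero.

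Let $p_j=(q/4)^j(j!)^{-3}$. Since $\binom nj\ge2^j$ for $j\le n/2$,

$$\binom njw_n\le\binom nj^{-2}\frac{q^j}{(j!)^3}w_{n-j}\quad(j\le n),\qquad\binom njw_n\le p_jw_{n-j}\quad(j\le n/2). \tag{2.9}$$

For fixed $m$ and any sequence $u_n\ge0$, the lower bound on $w$ gives

$$\sum_jp_ju_{j+m}\lesssim\Big(\sum_nw_n^2u_n^2\Big)^{1/2}. \tag{2.10}$$

Expand $Z_\zeta^nQ(G,H)$ by Leibniz' rule. Put the eight extra derivatives in (2.7) on the factor that has at most $n/2$ derivatives. Then (2.9), (2.10) and Young's inequality give

$$\|Q(G,H)\|_{w,\zeta,D'}\lesssim\|G\|_w\|H\|_{w,\zeta,D}+\|G\|_{w,D}\|H\|_{w,\zeta}. \tag{2.11}$$

Using (2.4) in place of (2.7), we get for each spatial Fourier mode $l$

$$\Big(\sum_nw_n^2\Big|\int\big(Z_\zeta^nQ(G,H)\big)^{\wedge}_l\,e^{-i\xi\cdot v}dv\Big|^2\Big)^{1/2}\lesssim\langle\xi\rangle^2\|G\|_w\|H\|_{w,\zeta}. \tag{2.12}$$

Both bounds also hold for $Q(H,G)$. They hold, with constants independent of $N$, for the *truncations* $w_n\mathbf 1_{n\le N}$ with $N\ge16$.

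Write $\rho_k[H]=\int\hat H_k\,dv$ and $\Omega_w(r)^2=\sum_nw_n^2r^{2n}$. Since $\rho_k[Z_\zeta H]=i((k,kt)-\zeta)\rho_k[H]$,

$$\sum_k\Omega_w\big(|(k,kt)-\zeta|\big)^2\Big(|\rho_k[H]|^2+|\rho_k[vH]|^2\Big)\lesssim\|H\|_{w,\zeta}^2. \tag{2.13}$$

For the second term we used Leibniz' rule and $nw_n\le w_{n-1}$.

### 2.4 The time‑dependent weight

Put $\omega_0=0$ and

$$\omega_n(t)=\frac n{10}\Big[(1+t)^{-1/4}+\Big(1+\frac t{n^2}\Big)^{-1/4}\Big],\qquad a_n(t)=\frac{\lambda^ne^{\omega_n(t)}}{(n!)^3},\qquad A_t=\Omega_{a(t)}.$$

Differentiation in $n$ gives $0\le\omega_{n+1}-\omega_n\le1/4$. So for $\frac12\le\vartheta\le1$, both $\vartheta^na_n(t)$ and $\vartheta^n(n+1)^{-3}a_n(t)$ are admissible with rate $4\vartheta\lambda/3$, uniformly in $t$. Also

$$\partial_ta_n\le-c\,n\langle t\rangle^{-5/4}a_n. \tag{2.14}$$

We write $a_n'=2^{-n}a_n$. This is the same weight with $\lambda/2$ in place of $\lambda$.

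**Lemma 2.2.**

*(a) For all $r,r'\ge0$, $A_t(r+r')\le A_t(r)\exp(3(2\lambda r')^{1/3})$. If $r'\le r$, then*
$$A_t(r+r')\lesssim A_t(r)A_t(r'/2)\langle r'\rangle^{-9}.$$

*(b) $A_t(r)\gtrsim\exp(2(\lambda r)^{1/3})$. For fixed $\vartheta<1$, $A_t(\vartheta r)\lesssim e^{-cr^{1/3}}A_t(r)$.*

*(c) Let $k\ne0$, $0\le\tau\le t$, $r=|k|\langle t\rangle$ and $\Lambda=A_t(r)/A_\tau(r)$. Then $\Lambda\lesssim(\langle\tau\rangle/\langle t\rangle)^6$. If $t\ge|k|^2$ and $t-\tau\ge t/(3|k|)$, then also $\Lambda\lesssim(|k|^2/t)^2$.*

*Proof.* (a) The binomial theorem and (2.9) give $A_t(r+r')\le A_t(r)\sum_j(2\lambda r')^j(j!)^{-3}$, which implies the first bound. If $r'\le r$, the terms with $j\le n/2$ make up at least half of the binomial sum. So

$$A_t(r+r')\le2A_t(r)\sum_j(\lambda r'/3)^j(j!)^{-3}.$$

This gives the second bound, because $1/3<1/2$.

(b) Let $x=(\lambda r)^{1/3}$. Then $(x^n/n!)^3\le a_nr^n\le(3x/n)^{3n}$. Taking $n=\lfloor x\rfloor$ gives $A_t(r)\gtrsim e^{2x}$. The terms $a_nr^n$ with $n>4x$ have sum $O(1)$. Those with $n<x/10$ have sum at most $(1+x)30^{0.3x}\lesssim e^{3x/2}$.

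Thus the indices outside $[x/10,4x]$ contribute a fraction $O(e^{-x/2})$ of $A_t(r)$, at every time. This proves (b). It also gives

$$\Lambda\lesssim e^{-x/2}+\max_{x/10\le n\le4x}e^{\omega_n(t)-\omega_n(\tau)}.$$

(c) Always $\Lambda\le1$. If $t\ge1$, $\tau\le t/2$ and $n\simeq r^{1/3}$, the first term of $\omega_n$ gives $\omega_n(\tau)-\omega_n(t)\gtrsim t^{1/3-1/4}$. This proves the first claim.

For the second, put $y=(t/|k|^2)^{1/3}\ge1$. For $n\simeq(|k|t)^{1/3}$ we have $t/n^2\simeq y$. By convexity of the second term of $\omega_n$,

$$\omega_n(\tau)-\omega_n(t)\gtrsim\frac{t-\tau}n\Big(1+\frac t{n^2}\Big)^{-5/4}\gtrsim y^2y^{-5/4}.$$

Since $x\gtrsim y$, we get $\Lambda\lesssim\exp(-cy^{3/4})\lesssim y^{-6}$. ∎

## 3. The linear equation with a prescribed field

For a family $u=(u_k(t))_{k\ne0}$, put

$$\|u\|_X^2=\int_0^\infty\langle t\rangle^6\sum_kA_t(|k|\langle t\rangle)^2|u_k(t)|^2dt.$$

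Thus $\|E\|_X^2=\int\langle t\rangle^6\|E\|_{a(t)}^2dt$. Let $\mathfrak B_\delta$ be the set of real, mean‑zero $\phi(t,x)$ whose Fourier coefficients are Lipschitz in $t$ and which satisfy, with $E=-\nabla\phi$,

$$\|E\|_X\le\delta,\qquad|\hat\phi_k(t)|+|\partial_t\hat\phi_k(t)|\le\frac{\delta^{1/2}}{A_t(|k|\langle t\rangle)}. \tag{3.1}$$

We always take $\delta$ small, depending on $\lambda$. Then (3.1) and (2.10) give, for rates $q\le4\lambda/3$,

$$\|\phi\|_{W^{1,\infty}}+\|\partial_t\phi\|_{L^\infty}\le\langle t\rangle^{-2},\qquad\sum_jp_j\|Z^{j+1}E\|_{L^\infty}\lesssim\delta^{1/2}\langle t\rangle^{-6}. \tag{3.2}$$

Let $\Pi H=P\int H\,dx$ and $L_*=L+\Pi$. The added term damps the conserved quantities; it will cancel in Section 7. For $t\ge\tau$, consider

$$\partial_tH+v\cdot\nabla_xH+E\cdot\nabla_vH+\nu L_*H=S+\nu R. \tag{3.3}$$

**Lemma 3.1.** *Let $\phi\in\mathfrak B_\delta$. There is a quadratic form $\mathcal I_t(H)\simeq\|H\|^2$ such that $\mathcal S$‑valued solutions of (3.3) satisfy*

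$$\frac d{dt}\mathcal I_t(H)+c\nu\|H\|_D^2\le C\big(\langle t\rangle^{-2}\|H\|^2+\|S\|\|H\|+\nu\|R\|_{D'}^2\big).$$

*The constants depend only on $Q$.*

*Proof.* For $k\ne0$ let $V=k\cdot v/|k|$, $P_0h=\mu\int h\,dv$, and

$$T_k=PVP^\perp+\eta_0P_0V.$$

For $h=(\rho+u\cdot v+\vartheta(|v|^2-3))\mu$, a direct computation gives

$${\rm Re}\langle[T_k,V]h,h\rangle=|P^\perp Vh|_0^2+\eta_0\Big(|\rho|^2+2{\rm Re}(\vartheta\bar\rho)-\frac{|k\cdot u|^2}{|k|^2}\Big).$$

Moreover $|P^\perp Vh|_0^2\gtrsim|u|^2+|\vartheta|^2$, because $Vh\in\ker L$ forces $u=0$ and $\vartheta=0$. So for a small fixed $\eta_0$, this form is positive definite on $\ker L$. The operator $T_k$ has finite rank and is built from polynomials times $\mu$. Hence for all $h$,

$${\rm Re}\langle[T_k,V]h,h\rangle\ge c|Ph|_0^2-C|P^\perp h|_D^2.$$

Define

$$\mathcal I_t(H)=\|e^{\phi/2}H\|^2-\eta\nu\sum_{k\ne0}|k|^{-1}{\rm Re}\langle iT_k\hat H_k,\hat H_k\rangle.$$

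The operator $v\cdot\nabla_x+E\cdot\nabla_v$ annihilates $e^\phi/\mu$. So the derivative of the first term is at most $-c\nu(\|P^\perp H\|_D^2+\|\Pi H\|^2)+C\,{\rm Err}$, where

$${\rm Err}=\langle t\rangle^{-2}\|H\|^2+\|S\|\|H\|+\nu\|R\|_{D'}\|H\|_D.$$

In the second term, transport contributes $-\eta\nu\sum_k{\rm Re}\langle[T_k,V]\hat H_k,\hat H_k\rangle$. The operator $\nu L$ contributes $O(\eta\nu\|P^\perp H\|_D\|H\|_D)$. After integration by parts in $v$, the remaining terms are $O({\rm Err})$. Choose $\eta$ small and apply Young's inequality. ∎

Put

$$|||H|||_{w,\zeta}=\sup_{t\ge\tau}\|H\|_{w,\zeta}+\Big(\nu\int_\tau^\infty\|H\|_{w,\zeta,D}^2\,dt\Big)^{1/2}.$$

**Proposition 3.2.** *Let $\phi\in\mathfrak B_\delta$, $H(\tau)\in\mathcal S$, and $S,R\in L^\infty_{\rm loc}([\tau,\infty);\mathcal S)$. Then (3.3) has a unique locally Lipschitz $\mathcal S$‑valued solution.*

*There is $q_*>0$, depending only on $Q$, with the following property. Suppose that $w$ has rate at most $q_*$, and that either*

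* *$\phi=0$, $w$ is admissible and independent of $t$, and $\zeta$ is arbitrary; or*
* *$\zeta=0$, and $w=a(t)$ or $w=a'(t)$.*

*Then $\mathcal E=\sum_nw_n^2\mathcal I_t(Z_\zeta^nH)$ satisfies*

$$\dot{\mathcal E}+c\nu\|H\|_{w,\zeta,D}^2\le g(t)\mathcal E+C\|S\|_{w,\zeta}\mathcal E^{1/2}+C\nu\|R\|_{w,\zeta,D'}^2,\qquad\int g\lesssim1, \tag{3.4}$$

*and*

$$|||H|||_{w,\zeta}\lesssim\|H(\tau)\|_{w,\zeta}+\int_\tau^\infty\|S\|_{w,\zeta}\,dt+\Big(\nu\int_\tau^\infty\|R\|_{w,\zeta,D'}^2dt\Big)^{1/2}, \tag{3.5}$$

*whenever the right side of (3.5) is finite. The same holds for truncations of $w$ and on finite time intervals.*

*Proof. Existence.* The function $\tilde H=e^{\phi/2}H$ should solve

$$(\partial_t+v\cdot\nabla_x)\tilde H+E\cdot\big(\nabla_v+\tfrac v2\big)\tilde H-\tfrac12\partial_t\phi\,\tilde H+\nu L\tilde H+\nu e^{\phi/2}\Pi(e^{-\phi/2}\tilde H)=e^{\phi/2}(S+\nu R).$$

Use Galerkin's method in the basis $e_{k,\beta}$ with $\zeta=0$. This basis is annihilated by $\partial_t+v\cdot\nabla_x$ and is orthogonal for every norm $\|\cdot\|_{(n)}$.

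The operator $E\cdot(\nabla_v+v/2)$ is skew. On bounded time intervals, its commutator with $Z^n$ is bounded by $\|\cdot\|_{(n)}$. By (2.7), the approximations therefore satisfy, on $[\tau,T]$,

$$\frac d{dt}\|\tilde H\|_{(n)}^2+\nu\|\tilde H\|_{(n),D}^2\le C_{n,T}\big(1+\|\tilde H\|_{(n)}^2+\nu\|\tilde H\|_{(n-1),D}^2\big),$$

where the last term is absent for $n=0$. Induction on $n$ and weak compactness give a solution. Uniqueness follows from Lemma 3.1.

*Estimates.* Take $w$ truncated, so that all sums are finite. Apply Lemma 3.1 to $Z_\zeta^nH$, with sources

$$Z_\zeta^nS-[Z^n,E\cdot\nabla_v]H\quad\text{and}\quad Z_\zeta^nR-[Z_\zeta^n,L_*]H.$$

With $C$ depending only on $Q$,

$$\|[Z_\zeta^n,L_*]H\|_{D'}\le\sum_{j\ge1}\binom njC^jj!\,\|Z_\zeta^{n-j}H\|_D.$$

For $L$, this is (2.7) with $G=\nabla^j\mu$. For $\Pi$, note that $\nabla_x$ commutes with $\Pi$, while commuting with $\nabla_v$ differentiates its kernel, which is a polynomial times $\mu(v)$.

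By (2.9), the weighted $\ell^2$ norm of these commutators is at most $\sum_{j\ge1}(Cq)^j\|H\|_{w,\zeta,D}$. The dissipation absorbs them if $q\le q_*$.

The field commutator is a sum of $\binom nj$ terms $Z^jE\cdot\nabla_vZ^{n-j}H$ for each $j\ge1$. For $j\le n/2$, (2.9) gives

$$\binom njw_n\le(n-j+1)\,p_{j-1}\,w_{n-j+1}.$$

By (3.2), these terms contribute at most $C\delta^{1/2}\langle t\rangle^{-5}\sum_nnw_n^2\|Z^nH\|^2$ to $\dot{\mathcal E}$. The decrease (2.14) of the weight absorbs this.

For $j>n/2$, use $\binom njw_n\le p_{n-j}w_j$, and put the factor containing $H$ in $L^\infty_x$. By (2.10), these terms contribute at most $C\langle t\rangle\|E\|_w\mathcal E$.

This proves (3.4) with $g=C\langle t\rangle^{-2}+C\langle t\rangle\|E\|_w$. Grönwall's lemma gives (3.5). Finally let the truncation index tend to infinity; (3.4) then holds in the sense of distributions. ∎

## 4. Linear Landau damping

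For $k\ne0$ put $B_k=ik\cdot v+\nu L$ and

$$h_k(t)=e^{-tB_k}\big(i|k|^{-2}k\cdot v\,\mu\big),\qquad K_k(t)=\int h_k(t)\,dv.$$

Note that $K_k(0)=0$. Let $*$ denote convolution on $[0,t]$, and define the resolvent $\Gamma_k$ by $\Gamma_k+K_k*\Gamma_k=K_k$.

**Lemma 4.1.** *There is $c_1>0$, depending only on $Q$, such that for all $k\ne0$ and $\nu\in[0,1]$,*

$$|K_k(t)|+|\dot K_k(t)|\lesssim e^{-c_1|kt|^{1/3}},\qquad\|e^{c_1|kt|^{1/3}}\Gamma_k\|_{L^2(0,\infty)}\lesssim1.$$

*Proof.* Apply (3.5) to $e^{ik\cdot x}h_k$, with $\phi=0$, $w_n=q_*^n(n!)^{-3}$ and $\zeta=(k,0)$. Since $\dot K_k=-ik\cdot\int vh_k$, (2.13) gives

$$|K_k|+|\dot K_k|\lesssim e^{-c_0|kt|^{1/3}}.$$

In particular, the Laplace transforms $\tilde K_k$ are uniformly Lipschitz on ${\rm Re}\,z\ge0$. We claim that

$$|1+\tilde K_k(z)|\ge c>0\qquad({\rm Re}\,z\ge0). \tag{4.1}$$

*Small $\nu$.* For $\nu=0$ we have $K_k^0=te^{-|kt|^2/2}$, and (4.1) is the classical Penrose stability of the Maxwellian for the repulsive interaction [MV, §2]. By Duhamel's formula and (2.4), $|K_k-K_k^0|\lesssim\nu\langle kt\rangle^3$. Combined with the decay above, this gives $\|K_k-K_k^0\|_{L^1}\lesssim\nu^{1/2}$. So (4.1) holds for $\nu\le\nu_0$, for some $\nu_0>0$.

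*The range $\nu_0\le\nu\le1$.* The function $h=h_k-h_k*\Gamma_k$ has density $\rho=\Gamma_k$ and solves

$$\partial_th+B_kh=-i|k|^{-1}\rho V\mu.$$

The continuity equation gives $\frac d{dt}(|h|_0^2+|k|^{-2}|\rho|^2)=-2\nu|P^\perp h|_D^2$. Add the corrector $-\eta\nu|k|^{-1}{\rm Re}\langle iT_kh,h\rangle$ of Lemma 3.1. The only new term in its derivative is

$$-\eta\nu|k|^{-2}\Big(\eta_0|\rho|^2-{\rm Re}\big(\bar\rho\langle P^\perp h,V^2\mu\rangle\big)\Big)\le C\eta\nu|h|_D|P^\perp h|_D.$$

So, as in that lemma, $\nu\int|h|_D^2dt\lesssim1$. Hence $\|\Gamma_k\|_{L^2}\lesssim1$ and $|\tilde\Gamma_k(z)|\lesssim({\rm Re}\,z)^{-1/2}$.

Now $(1+\tilde K_k)(1-\tilde\Gamma_k)=1$ for ${\rm Re}\,z>0$. Therefore, for ${\rm Re}\,z\ge0$ and $0<y<1$,

$$|1+\tilde K_k(z)|\ge|1+\tilde K_k(z+y)|-Cy\ge cy^{1/2}-Cy.$$

A small fixed $y$ gives (4.1).

*The resolvent.* By (4.1) and Plancherel's theorem, $(I+K_k*)^{-1}$ is bounded on $L^2(0,T)$, uniformly in $T,k,\nu$. Let $m(t)=e^{c_1|kt|^{1/3}}$. Then

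$$(I+K_k*)(m\Gamma_k)=mK_k-\int_0^tK_k(t-\tau)\Big(\frac{m(t)}{m(\tau)}-1\Big)(m\Gamma_k)(\tau)\,d\tau.$$

The last operator has norm at most $\|(m-1)K_k\|_{L^1}$, which tends to zero uniformly as $c_1\to0$. Absorb it and let $T\to\infty$. ∎

**We now fix $\lambda$** so that $4\lambda/3\le\min\{q_*,\lambda_0\}$ and $3(2\lambda)^{1/3}\le c_1/2$. By Lemma 2.2(a), for $\tau\le t$,

$$A_t(|k|\langle t\rangle)\le A_\tau(|k|\langle\tau\rangle)\,e^{\frac{c_1}2|k(t-\tau)|^{1/3}}. \tag{4.2}$$

Since $(I+K_k*)^{-1}=I-\Gamma_k*$, Young's inequality gives

$$\|(I+K*)^{-1}u\|_X\lesssim\|u\|_X. \tag{4.3}$$

## 5. The density formula

Fix $\phi\in\mathfrak B_\delta$ and assume $\varepsilon\le\delta$. Let $\chi=\frac16(|v|^2-3)\mu$. Consider

$$\partial_tG+v\cdot\nabla_xG+\nu L_*G-\nu Q(G,G)=\mathcal F:=-E\cdot\nabla_v(\mu+G)-\nu\|E\|^2\chi, \tag{5.1}$$

with $G(0)=F_{\rm in}-\mu$.

**Lemma 5.1.** *Equation (5.1) has a solution $G\in C^1([0,\infty);\mathcal S)$ with*

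$$|||G|||_a\lesssim\delta,\qquad\|G(t)\|_{a'(t)}\lesssim\delta e^{-c(\nu t)^\alpha}. \tag{5.2}$$

*Proof.* Use Proposition 3.2 with $S=-E\cdot\nabla\mu-\nu\|E\|^2\chi$ and $R=Q(G,G)$. We have $\|G(0)\|_{a(0)}\le\varepsilon$ and $\int\|S\|_a\lesssim\delta$. By (2.11),

$$\Big(\nu\int\|Q(G,H)\|_{w,\zeta,D'}^2+\|Q(H,G)\|_{w,\zeta,D'}^2\,dt\Big)^{1/2}\lesssim|||G|||_w\,|||H|||_{w,\zeta}. \tag{5.3}$$

The contraction principle gives a solution, unique in a small ball, with the first bound. It is $C^1$ by the equation.

For the decay, split the velocities at $|v|=v_0\ge1$. By (2.6),

$$\|H\|^2\le Cv_0^{2\kappa}\|H\|_D^2+4v_0^{-2}\|ZH\|^2.$$

Apply this to $Z^nG$ for $n<N$, with $v_0$ a large multiple of $N^3$. Since $a_n'\lesssim(n+1)^3a_{n+1}'$, we obtain

$$\|G\|_{a'}^2\lesssim N^{6\kappa}\|G\|_{a',D}^2+4^{-N}\|G\|_a^2.$$

Now use (3.4) with $w=a'$. The term containing $R$ is absorbed, by (2.11). By Lemma 2.2(b), $\int_{t/2}^t\|S\|_{a'}\lesssim\delta e^{-ct^{1/3}}$. Grönwall's lemma on $[t/2,t]$ gives

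$$\|G(t)\|_{a'}^2\lesssim\delta^2\big(e^{-c\nu tN^{-6\kappa}}+4^{-N}+e^{-ct^{1/3}}\big).$$

Choose $N\simeq1+(\nu t)^{1/(1+6\kappa)}$. ∎

### Switching off the field

For $t\ge\tau$, let $G_\tau$ solve (5.1) with $\mathcal F$ replaced by $0$ and with $G_\tau(\tau)=G(\tau)$. The same contraction argument applies, now with the weight *frozen at time $\tau$*. It gives

$$|||G_\tau|||_{a(\tau)}\lesssim\delta,\qquad|||G_0|||_{a(0)}\lesssim\varepsilon. \tag{5.4}$$

Let $U_\tau(t)$ be the solution operator, from time $\tau$ to time $t$, of the linearized equation

$$\partial_tH+v\cdot\nabla_xH+\nu L_*H=\nu\big(Q(G_\tau,H)+Q(H,G_\tau)\big).$$

By (3.5) and (5.3), iteration converges in every truncated norm, so $U_\tau$ is defined on $\mathcal S$. For each of the weights of Section 2.4 frozen at time $\tau$, and for every shift,

$$|||U_\tau H|||_{w,\zeta}\lesssim\|H\|_{w,\zeta}. \tag{5.5}$$

**Lemma 5.2.** *For all $k$ and $t$,*

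$$\rho_k[G(t)]=\rho_k[G_0(t)]+\int_0^t\rho_k[U_\tau(t)\mathcal F(\tau)]\,d\tau.$$

*Proof.* On compact time sets, $G$, $G_\tau$ and their time derivatives are bounded in $\mathcal S$. Hence $G(\tau+h)-G_\tau(\tau+h)$ is $O(h)$ in $\mathcal S$, locally uniformly in $\tau$. For each $\tau$ it equals $h\mathcal F(\tau)+o(h)$ as $h\downarrow0$.

For $t\ge\tau+h$, the difference $H=G_{\tau+h}-G_\tau$ solves (3.3) with $E=0$, $S=0$ and

$$R=Q(G_\tau,H)+Q(H,G_\tau)+Q(H,H).$$

Use (3.5) and (5.3) with the weight $\lambda^n(n!)^{-3}$ truncated at $16$. They give first $|||H|||=O(h)$, and then $|||H-hU_\tau\mathcal F(\tau)|||=o(h)$.

So $\tau\mapsto\rho_k[G_\tau(t)]$ is Lipschitz on $[0,t]$, with right derivative $\rho_k[U_\tau(t)\mathcal F(\tau)]$. Integrate, and use $G_t(t)=G(t)$. ∎

The same difference estimate shows that $U_\tau(t)H$ is continuous in $\tau$.

We expand $E$ in Fourier series. For $l\ne0$ write

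$$U_\tau(t)\big[e^{il\cdot x}\nabla_v(\mu+G(\tau))\big]=H^{\tau,l}(t)+W^{\tau,l}(t),\qquad H^{\tau,l}(t)=e^{il\cdot x}e^{-(t-\tau)B_l}\nabla\mu.$$

Put $M_{kl}(t,\tau)=\rho_k[W^{\tau,l}(t)]$ and $\varrho_k=|k|^2\hat\phi_k$. For $k\ne0$, Lemma 5.2 becomes

$$\rho_k[G]+K_k*\varrho_k=\rho_k[G_0]-\int_0^t\sum_{l\ne0}M_{kl}(t,\tau)\cdot\hat E_l(\tau)\,d\tau-\nu\int_0^t\|E(\tau)\|^2\rho_k[U_\tau(t)\chi]\,d\tau. \tag{5.6}$$

**Lemma 5.3.** *Let $d=|(k-l,\,kt-l\tau)|$. With $\mathsf m\lesssim\delta$,*

$$\sum_k\frac{A_\tau(d)^2}{\langle d\rangle^2}|M_{kl}|^2\le\mathsf m^2\langle\tau\rangle^2,\qquad\text{and for }k=l,\quad A_\tau(d/2)\,|M_{ll}|\le\mathsf m\langle d\rangle^4. \tag{5.7}$$

*Proof.* Take $\zeta=(l,l\tau)$. At time $\tau$ we have $Z_\zeta(e^{il\cdot x}u)=e^{il\cdot x}Zu$. Let

$$w_n=(n+1)^{-3}a_n(\tau)\simeq a_{n+1}(\tau),\qquad w'_n=2^{-n}w_n.$$

Then $\Omega_w(r)\gtrsim A_\tau(r)/\langle r\rangle$ and $\Omega_{w'}(r)\gtrsim A_\tau(r/2)/\langle r\rangle$.

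By (3.5), $|||H^{\tau,l}|||_{w,\zeta}\lesssim1$. The function $W=W^{\tau,l}$ has initial value $e^{il\cdot x}\nabla_vG(\tau)$. It solves (3.3) with $E=0$, $S=0$ and

$$R=Q(G_\tau,W+H^{\tau,l})+Q(W+H^{\tau,l},G_\tau).$$

By (3.5), (5.3) and (5.4),

$$|||W|||_{w,\zeta}\lesssim\delta\langle\tau\rangle,\qquad|||W|||_{w',\zeta}\lesssim\delta+\langle\tau\rangle\|G(\tau)\|_{a'(\tau)}.$$

The first bound and (2.13) give the first part of (5.7). The second bound and the decay in (5.2) give

$$\nu\,|||W|||_{w',\zeta}\lesssim\delta. \tag{5.8}$$

For $k=l$ we have $d=|l|(t-\tau)$, and we must remove the factor $\langle\tau\rangle$. Since $\Pi$ does not act on the mode $l$, Duhamel's formula for free transport gives

$$\rho_l[Z_\zeta^nW(t)]=\iint e^{-il\cdot v(t-\tau)}Z^n\nabla_vG(\tau)\,dx\,dv+\nu\int_\tau^t\!\!\int e^{-il\cdot v(t-t')}\big(Z_\zeta^n(R-LW)(t')\big)^\wedge_l\,dv\,dt'.$$

Take the $\ell^2$ norm in $n$ with weight $w'$. The left side becomes $\Omega_{w'}(d)|M_{ll}|$. Under the $x$‑integral we may replace $\nabla_v$ by $Y$, so the first term on the right is $O(\delta)$. By (2.12) and (5.8), the second is $O(\delta(t-\tau)\langle d\rangle^2)=O(\delta\langle d\rangle^3)$. ∎

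## 6. The echo estimate

**Lemma 6.1.** *Let $M$ be any kernel satisfying (5.7). Then*

$$\Big\||k|^{-1}\int_0^t\sum_{l\ne0}M_{kl}(t,\tau)\cdot u_l(\tau)\,d\tau\Big\|_X\lesssim\mathsf m\,\|u\|_X.$$

*Proof.* We may take $\mathsf m=1$. Let $r=|k|\langle t\rangle$, $r_1=|l|\langle\tau\rangle$ and $\Lambda=A_t(r)/A_\tau(r)$. Then $r\le r_1+d$. We must show that

$$\mathcal K=\frac{\langle t\rangle^3}{\langle\tau\rangle^3}\,\Lambda\,\frac{A_\tau(r)}{A_\tau(r_1)}\,\frac{|M_{kl}|}{|k|}\,\mathbf 1_{\tau\le t}$$

is the kernel of a bounded operator on $L^2(\mathbb R_+;\ell^2)$. We split it into three regions and use Lemma 2.2(a),(c) in each.

*Region 1: $d\ge r_1$.* Here $A_\tau(r)\lesssim A_\tau(d)A_\tau(r_1)r_1^{-9}$. Also $\langle d\rangle\lesssim rr_1$ and $\Lambda\lesssim(\langle\tau\rangle/\langle t\rangle)^5$. Hence

$$\mathcal K\lesssim\langle t\rangle^{-1}r_1^{-5}\cdot\frac{A_\tau(d)|M_{kl}|}{\langle d\rangle\langle\tau\rangle}.$$

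The last factor has $\ell^2_k$ norm at most $1$. So this part is Hilbert–Schmidt.

*Region 2: $d<r_1$ and $k=l$.* Here $A_\tau(r)\lesssim A_\tau(r_1)A_\tau(d/2)\langle d\rangle^{-9}$. So $\mathcal K\lesssim\langle d\rangle^{-5}\le\langle t-\tau\rangle^{-5}$, and Young's inequality applies.

*Region 3: $d<r_1$ and $k\ne l$.* The same inequality for $A_\tau(r)$, with the first part of (5.7), gives

$$\mathcal K\lesssim\Lambda^{1/2}\langle\tau\rangle|k|^{-1}\langle d\rangle^{-8}.$$

We claim that $\Lambda^{1/2}\langle\tau\rangle\lesssim|k|^2\langle d\rangle$. This is clear if $\tau\le2d$ or $\tau\le|k|^2$. Otherwise, the identity

$$k(t-\tau)=(kt-l\tau)-(k-l)\tau$$

gives $|k|(t-\tau)\ge\tau-d\ge\tau/2$. Thus $t-\tau\ge t/(3|k|)$ and $t\ge|k|^2$. Lemma 2.2(c) gives $\Lambda^{1/2}\lesssim|k|^2/t$, which proves the claim.

Since $|k|\lesssim|l|\langle d\rangle$, we conclude that

$$\mathcal K\lesssim\min\{|k|,|l|\}\,\langle k-l\rangle^{-4}\langle kt-l\tau\rangle^{-2}.$$

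Both $\sum_k\int\mathcal K\,dt$ and $\sum_l\int\mathcal K\,d\tau$ are uniformly bounded. Schur's test finishes the proof. ∎

## 7. Proof of the theorem

### Existence and statements 1–3

For $\phi\in\mathfrak B_\delta$, let $G$ be given by Lemma 5.1. Define $\varrho^+$ by

$$\varrho_k^++K_k*\varrho_k^+=\rho_k[G]+K_k*\varrho_k\qquad(k\ne0),$$

and let $\phi^+$ be the real, mean‑zero potential with $\hat\phi^+_k=|k|^{-2}\varrho^+_k$. We show that $\phi\mapsto\phi^+$ maps $\mathfrak B_\delta$ into itself.

Consider the three terms on the right of (5.6).

* By (5.4), (2.13) and Lemma 2.2(c), the first has $X$‑norm $O(\varepsilon)$.
* By Lemmas 5.3 and 6.1, the second, divided by $|k|$, has $X$‑norm $O(\delta^2)$.
* By (5.5), (2.13) and Lemma 2.2(c), the $A_t$‑weighted $\ell^2_k$ norm of the third is at most $C\int_0^t\|E\|^2(\langle\tau\rangle/\langle t\rangle)^6d\tau\lesssim\delta^2\langle t\rangle^{-6}$. So its $X$‑norm is $O(\delta^2)$.

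By (4.3), $\|\nabla\phi^+\|_X\le C_1(\varepsilon+\delta^2)$, for some $C_1\ge1$. Take $\delta=2C_1\varepsilon$. For small $\varepsilon_0$, the first condition in (3.1) holds for $\phi^+$.

Next, the continuity equation and $K_k(0)=0$ give

$$\varrho^+_k=\rho_k[G]+K_k*(\varrho_k-\varrho^+_k),\qquad\partial_t\varrho^+_k=-ik\cdot\rho_k[vG]+\dot K_k*(\varrho_k-\varrho^+_k).$$

By (2.13), (5.2), Lemma 4.1, (4.2) and Cauchy–Schwarz, both are $O(|k|\delta/A_t(|k|\langle t\rangle))$. Since $C\delta\le\delta^{1/2}$, the second condition in (3.1) holds too.

Give $\mathfrak B_\delta$ the topology of locally uniform convergence of each Fourier coefficient. The set is convex. It is compact by the Arzelà–Ascoli theorem and Fatou's lemma. By (3.1), convergence in it implies convergence in $C_{\rm loc}([0,\infty);C^\infty_x)$.

For two potentials, the difference $H=G^{(1)}-G^{(2)}$ solves (3.3) with field $E^{(1)}$ and

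$$\begin{aligned}S&=-(E^{(1)}-E^{(2)})\cdot\nabla_v(\mu+G^{(2)})-\nu\big(\|E^{(1)}\|^2-\|E^{(2)}\|^2\big)\chi,\\ R&=Q(G^{(1)},H)+Q(H,G^{(2)}).\end{aligned} \tag{7.1}$$

The truncated estimate (3.5) on finite intervals, together with (5.3), shows that $\phi\mapsto\phi^+$ is continuous. The Schauder–Tychonoff theorem gives a fixed point. For it, $\varrho_k=\rho_k[G]$ for all $k\ne0$.

We check that the artificial terms cancel. Taking moments of (5.1), the mass $\iint G$ solves $\dot y=-\nu y$, so it vanishes. Hence $-\Delta\phi=\int G\,dv$. Therefore $\iint E(\mu+G)=0$ and $\frac d{dt}\|E\|^2=-2\iint E\cdot vG$.

It follows that $\iint vG$ and $\iint|v|^2G+\|E\|^2$ also solve $\dot y=-\nu y$. They vanish by (1.2). Thus $\Pi G=-\|E\|^2\chi$, and $F=\mu+G$ solves (1.1).

Take $\lambda_1=\lambda/2$. Statement 2 is contained in (5.2). Statement 1 follows from (5.2), (2.13) and Lemma 2.2(b).

For statement 3, let $\xi$ be the Fourier variable of $v$. For $k\ne0$ we have $t^s\lesssim1+|\xi|^s+|\xi+kt|$. By (2.1),

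$$t^s\Big\|G-\int G\,dx\Big\|_{L^2(dx\,dv)}\lesssim\|G\|_D+\|YG\|_D.$$

Now use the first bound in (5.2).

### Uniqueness

Any other solution in $C^1([0,\infty);\mathcal S)$ obeys the conservation laws, and so solves (5.1) with its own field. Suppose it agrees with ours up to time $t_0$.

On a short interval after $t_0$, its triple norm, truncated at $16$, is $O(\delta)$ by continuity. In (7.1), the truncated norm of $S$ is at most a constant times that of $H$. So (3.5) and (5.3) force $H=0$ on a short interval after $t_0$. The two solutions therefore agree for all time.

### Nonnegativity

Let $f=F/\varpi$ and $m(t)=\sup_{x,v}(-f)_+$. On a bounded time interval, $f$ is bounded in $C^2$, $|f|\le C\varpi$, and $m$ is Lipschitz.

Suppose $m(t)>0$, and consider a point where $f=-m$. There $\nabla f=0$ and $\langle v\rangle^2\le C(1+|\log m|)$. The function $F_m=F+m\varpi$ is nonnegative and vanishes at that point, so $Q(F_m,F_m)\ge0$ there. By (2.5),

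$$Q(F,F)=Q(F_m,F_m)-mQ(F_m,\varpi)-mQ(\varpi,F)\ge-Cm\langle v\rangle^2\varpi.$$

The equation now gives $\dot m\le Cm(1+|\log m|)$ almost everywhere. Since $m(0)=0$, Osgood's lemma gives $m\equiv0$.

### Statement 4

Let $H=F^\nu-F^0$ and $E_H=E^\nu-E^0$. Then $H(0)=0$ and

$$\partial_tH+v\cdot\nabla_xH+E^\nu\cdot\nabla_vH=-E_H\cdot\nabla_vF^0+\nu Q(F^\nu,F^\nu).$$

Let $X'$ be the norm $X$ with $\lambda/2$ in place of $\lambda$. Lemma 6.1 and (4.3) hold for this radius too. Put

$$y=\sup_t\langle t\rangle^{-1-2s}\|H(t)\|_{a'(t)}.$$

Both $y$ and $\|E_H\|_{X'}$ are finite.

Reducing the radius absorbs any fixed loss of derivatives. So (2.8), (2.11), (5.2) and $Q(\mu,\mu)=0$ give

$$\|Q(F^\nu,F^\nu)\|_{a''}\lesssim\delta\langle t\rangle^{2s},\qquad a''_n=(3/4)^na_n. \tag{7.2}$$

By (2.9) and (2.10), $\|E_H\cdot\nabla_vF^0\|_{a'}\lesssim\langle t\rangle\|E_H\|_{a'}$. Apply Proposition 3.2 on $[0,t]$, with collision frequency zero and with the whole right side as $S$. This gives

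$$y\lesssim\|E_H\|_{X'}+\nu\delta. \tag{7.3}$$

Let $\mathsf T_t=e^{-tv\cdot\nabla_x}$. Duhamel's formula gives

$$\rho_k[H]+K_k^0*\rho_k[H]=\int_0^t\rho_k\Big[\mathsf T_{t-\tau}\big(-E_H\cdot\nabla_v(F^0-\mu)-E^\nu\cdot\nabla_vH+\nu Q(F^\nu,F^\nu)\big)(\tau)\Big]d\tau.$$

For any $J$, the proof of Lemma 5.3 with $\nu=0$ shows that the kernel $\rho_k[\mathsf T_{t-\tau}(e^{il\cdot x}\nabla_vJ(\tau))]$ satisfies (5.7) at radius $\lambda/2$, with $\mathsf m\lesssim\sup_\tau\|J(\tau)\|_{a'}$. We apply Lemma 6.1 twice.

* With $J=F^0-\mu$ and $u=E_H$, the first term contributes $O(\delta\|E_H\|_{X'})$.
* With $J=\langle\tau\rangle^{-3}H$ and $u=\langle\tau\rangle^3E^\nu$, the second contributes $O(\delta y)$. Here $\|\langle\tau\rangle^3E^\nu\|_{X'}\lesssim\delta$ by Lemma 2.2(b).

The third term has $X'$‑norm $O(\nu\delta)$. Indeed, free transport preserves the norm in (7.2) when the weight is frozen. We then use (2.13) and $A_t(r/2)\lesssim e^{-cr^{1/3}}A_\tau(3r/4)$.

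By (4.3),

$$\|E_H\|_{X'}\lesssim\delta\|E_H\|_{X'}+\delta y+\nu\delta.$$

Together with (7.3), this gives $y\lesssim\nu\delta$, which is the first bound in statement 4. The second follows from (2.13) and Lemma 2.2(b). The theorem is proved. ∎
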